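\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Res}{Res}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
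\newcommand{\IP}{\mathbb{P}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\Qbar}{\overline{\IQ}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Wt}{\widetilde{W}}
\newcommand{\scn}{\mathrm{sc}}

\title[Integral special points and Enriques surfaces]{Integral special points and Enriques surfaces \\ with complex multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, with finitely many exceptions, a special point on a Shimura variety of abelian type meets a given special subvariety \(Z\) modulo many primes, unless it lies on a special subvariety of positive dimension disjoint from \(Z\). We deduce that only finitely many Enriques surfaces whose K3 cover has complex multiplication and Picard number at most \(16\) have potentially good reduction outside a given finite set of primes. The proof uses the recently announced zero-free half-plane for Dedekind zeta functions.
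\end{abstract}

\maketitle

\section{Introduction}
Let \(X\) be a connected Shimura variety of abelian type, such as the moduli space \(\mathcal A_g\) of principally polarized abelian varieties or a period space of K3 surfaces. Its \emph{special subvarieties} are the components of its Hodge loci. Those of dimension \(0\), the \emph{special points}, correspond to objects with complex multiplication (CM). Let \(Z \subset X\) be a finite union of special subvarieties, and let \(k \subset \IC\) be a number field over which \(X\) and \(Z\) are defined. We fix a separated model of \(X\) of finite type over \(\cO_k\). For \(x \in X(\Qbar)\) we put \(d(x) \coloneqq [k(x):k]\). Degrees of subvarieties refer to a projective embedding of the Baily--Borel compactification.

\begin{definition}
We denote by \(S(x)\) the set of primes \(\ell\) such that the Zariski closures of \(x\) and \(Z\) in the model meet in characteristic \(\ell\). Given a set of primes \(S\), we call \(x\) \emph{\(S\)-integral} if \(S(x) \subset S\).
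\end{definition}

A change of model alters \(S(x)\) only within a finite set independent of \(x\).

\begin{example}
If \(X\) is the \(j\)-line and \(Z = \{0\}\), the \(S\)-integral special points are the singular moduli which are \(S\)-units. Habegger \cite{Hab} showed that they are finite in number for \(S = \emptyset\) (see also \cite{BHK,Li}), and Herrero, Menares and Rivera-Letelier \cite{HMRL} did so for every finite \(S\). These results are modular analogues of Ih's conjecture on torsion points \cite{BIR}.
\end{example}

In higher dimension, \(X\) may contain a special subvariety \(W\) of positive dimension which is disjoint from \(Z\). The closures of \(W\) and \(Z\) then meet only over a finite set \(S\), so the infinitely many special points of \(W\) are all \(S\)-integral. Our main theorem says that almost all integral special points lie on such a subvariety.

\begin{theorem}[see \S\ref{subsec:finiteness}] \label{thm:main}
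Let \(B \subset X\) be a closed subvariety defined over \(k\), and let \(\kappa, \varepsilon > 0\). For all but finitely many special points \(x \in B\) with \(|S(x)| \leq (\log d(x))^\kappa\), there is a special subvariety \(W\) of positive dimension such that
\[
    x \in W \subset B \setminus Z.
\]
Moreover, the union of the conjugates of \(W\) over \(k\) has degree at most \(d(x)^\varepsilon\).
\end{theorem}

No condition is imposed on the CM field of \(x\), on its endomorphism ring, or on the codimension of \(Z\). Special points of bounded degree are finite in number, so the theorem applies to the \(S\)-integral special points for each finite \(S\).

\begin{remark} \label{rmk:halfplane}
One input is so far available only in preprint form: \emph{the Dedekind zeta function of a number field has no zero with real part greater than \(7/8\)}. This is contained in a theorem of Liu \cite[Theorem~17.1]{Liu}, which extends the result of OpenAI \cite{OAI} on Dirichlet \(L\)-functions. We have not checked its proof, and all theorems of this introduction depend on it. It enters only through Lemma~\ref{lem:input}, where any fixed half-plane \(\operatorname{Re} s > \theta\) with \(\theta < 1\), hence also the generalized Riemann hypothesis, would serve.
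\end{remark}

Habegger and Pazuki \cite{HabP} proved finiteness for curves of genus \(2\) with potentially good reduction everywhere and with CM by the maximal order of a cyclic quartic field containing a given real quadratic field (see also \cite{GL}). They asked what happens for other fields and orders, in higher genus, and outside a finite set of primes. The answer is the following.

\begin{corollary}[see \S\ref{subsec:finiteness}] \label{cor:curves}
Fix \(g \geq 2\) and a finite set \(S\). All but finitely many curves of genus \(g\) over \(\Qbar\) with CM Jacobian and potentially good reduction outside \(S\) lie on special subvarieties of \(\mathcal A_g\) of positive dimension which consist of Jacobians of smooth curves. These curves are finite in number for every \(S\) if and only if no such subvariety exists.
\end{corollary}

The second part of the paper concerns K3 surfaces covering an Enriques surface. Let \(L\) be a lattice of signature \((2,n)\), \(\cD\) the space of positive definite planes in \(L \otimes \IR\), and \(\Gamma \subset \mathrm O^+(L)\) a congruence subgroup. A \emph{Heegner divisor} on \(X = \Gamma \backslash \cD\) is the image of a finite union of hyperplanes \(v^\perp\), where \(v \in L\) and \(v^2 < 0\). In this case the exceptional subvarieties can be fixed once and for all.

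\begin{theorem}[see \S\ref{subsec:heegner}] \label{thm:heegner}
For every Heegner divisor \(Z \subset X\) there is a finite union \(E\) of special subvarieties, disjoint from \(Z\), such that for each \(\kappa\) only finitely many special points \(x \notin E\) satisfy \(|S(x)| \leq (\log d(x))^\kappa\).
\end{theorem}

Enriques surfaces are parametrized by the complement of the Heegner divisor of vectors of square \(-2\) for the lattice \(\mathbf\Lambda^- \coloneqq \mathbf U \oplus \mathbf U(2) \oplus \mathbf E_8(-2)\). Brandhorst, Sonel and Veniani \cite{BSV} determined which complex K3 surfaces cover one. The obstruction is a vector of square \(-2\) in a definite lattice which varies in a genus, and they show that, apart from finitely many cases coming from \emph{idoneal} genera, some class of the genus has no such vector. We ask whether the Enriques involution survives reduction modulo primes. At a superspecial prime a second definite genus appears, and now \emph{every} conjugate of the surface has to avoid the bad classes.

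A surface over \(\Qbar\) has \emph{potentially good reduction} at \(\ell\) if it extends to a smooth proper algebraic space over the valuation ring of every place of \(\Qbar\) above \(\ell\). The Picard number of a K3 surface with CM is even.

\begin{theorem}[see \S\ref{subsec:enriques}] \label{thm:enriques}
Let \(S\) be a finite set of primes. Consider the isomorphism classes of Enriques surfaces over \(\Qbar\) which have potentially good reduction outside \(S\) and whose K3 cover has CM. Let \(\rho\) be the Picard number of the cover.
\begin{enumerate}[(i)]
    \item Only finitely many of them have \(\rho \leq 16\).
    \item All but finitely many of those with \(\rho \in \{18,20\}\) belong to a finite list of families, independent of \(S\), each parametrized by a modular curve or by a product of two modular curves.
\end{enumerate}
\end{theorem}

\begin{example}
The families in (ii) cannot be omitted. Take elliptic curves \(E_1,E_2\) with CM and points \(a_i \in E_i\) of order \(2\). Lieberman's involution \((u_1,u_2) \mapsto (a_1-u_1, a_2+u_2)\) acts freely on the Kummer surface of \(E_1 \times E_2\) whenever \(2\) is invertible. The quotient has potentially good reduction at all odd primes, and both values of \(\rho\) occur infinitely often.
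\end{example}

Unlike Schröer's theorem on Enriques surfaces over \(\IZ\) \cite{Sch}, Theorem~\ref{thm:enriques} places no bound on the field of definition. Our proofs are not effective, and we do not determine the list in (ii). Polarized K3 surfaces and cubic fourfolds are treated in Remark~\ref{rmk:others}.

The proof of Theorem~\ref{thm:main} runs as follows. We take a subvariety \(W\) through \(x\) of minimal dimension among those of very small degree, and we show that it is special. If \(W\) meets \(Z\), then at a suitable prime \(\ell\) the conjugates of \(x\) reduce into a definite genus which contains a point of \(Z\). If they all avoid \(Z\), then at a deeper level they occupy only a small part of the mass of the genus. A determinant argument then places them on a hypersurface of \(W\), which contradicts minimality.

The outline is that of Linnik's ergodic method \cite{Lin}, with his basic lemma replaced by the determinant method of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB}. The use of small split primes to compare Galois and Hecke actions comes from work on the André--Oort conjecture \cite{Edi,KY,UY14}. The linearity argument in Proposition~\ref{prop:special} adapts an idea of Moonen \cite{Moo}. Binyamini, Schmidt and Yafaev \cite{BSY} had already combined height bounds for special points with point counting.

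\subsection{Contents of the paper}
Section~\ref{sec:integral} contains the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:curves}. In Section~\ref{sec:enriques} we study the special subvarieties which avoid a Heegner divisor, and we deduce Theorems~\ref{thm:heegner} and~\ref{thm:enriques}.

\section{Integral special points} \label{sec:integral}

After fixing conventions in \S\ref{subsec:conventions}, we construct \(W\) in \S\ref{subsec:minimal} and bound the height of its Mumford--Tate group in \S\ref{subsec:heights}. The genus of superspecial points is described in \S\ref{subsec:genus}. In \S\ref{subsec:mass} we bound the mass of the classes which avoid \(Z\), and \S\ref{subsec:finiteness} completes the proof.

\subsection{Conventions} \label{subsec:conventions}
By the definition of abelian type and \cite[Proposition~1.15]{Del}, some finite cover of \(X\) is a special subvariety of a Siegel modular variety. Passing to this cover and enlarging \(k\) changes degrees by bounded factors and adds at most a fixed finite set to \(S(x)\). After pulling back \(B\) and \(Z\), we may therefore assume that \(X\) is the following variety.

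Let \(K \subset \GSp_{2g}(\hat\IZ)\) be an open subgroup of the principal congruence subgroup of some level \(n \geq 3\). Let \(\Sh_K\) be the Siegel modular variety of level \(K\), with points \([z,a]\), and let \(X = \Gamma \backslash \fH_g\) be the component of the points \([z,1]\), where \(z\) lies in the Siegel space \(\fH_g\). We embed the Satake compactification of \(X\) in \(\IP^N\) over \(k\) by modular forms \(F_0,\dots,F_N\) of equal weight, and we write \(h\) for the absolute logarithmic Weil height. Outside finitely many primes, the model of \(X\) is a component of the moduli scheme and the embedding extends to it.

Suppose that Theorem~\ref{thm:main} fails, and let \(x\) run through an infinite sequence of distinct counterexamples. We freely discard finitely many terms. Constants, including implied ones, are independent of \(x\). Let \(D\) be the absolute discriminant of the center of the endomorphism ring of \(x\), and let \(z\) be a lift of \(x\) to a fixed finite union of translates of Siegel's fundamental domain. By \cite[Theorem~3.1]{PT}, the entries of \(z\) are algebraic, of bounded degree and logarithmic height \(O(1+\log D)\). Hence \(D \to \infty\) and \(d(x) \leq D^{O(1)}\). By \cite{Tsi}, also \(d(x) \gg D^c\) for some \(c > 0\).

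\begin{definition}
A quantity depending on \(x\) is \emph{small} if it is at most \(\exp((\log\log D)^C)\) for some constant \(C\). A matrix is \emph{low} if its entries are algebraic, of bounded degree and small logarithmic height. A space of matrices is low if it has a low basis.
\end{definition}

Thus \(\log D\) and \(|S(x)|\) are small, and a small quantity is eventually less than \(d(x)^\varepsilon\). If \(a, b \geq 1\) are small, so are \(ab\) and \(a^{\log b}\).

Let \(P\) be the projector of \(\IC^{2g}\) onto the \((-1,0)\)-part of the Hodge structure \(z\). It is low and satisfies \(\overline P = 1-P\). The Hodge cocharacter is \(\mu(a) = aP + 1-P\), and its Galois conjugates generate the Mumford--Tate torus \(T\) of \(z\). In particular, the Lie algebra \(\mathfrak t\) of \(T\) is low.

\begin{lemma} \label{lem:input}
\begin{enumerate}[(a)]
    \item The height \(h(x)\) is small.
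    \item Let \(M/\IQ\) be a Galois extension of bounded degree with \(\log|d_M|\) small, and let \(b\) be small. There is a small \(y\) such that each conjugacy class of \(\Gal(M/\IQ)\) is the Frobenius class of more than \(b\) unramified primes \(p \leq y\).
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The abelian variety \(x\) has an isogeny of degree \(D^{O(1)}\) to a product of abelian varieties with CM by the maximal orders of CM fields \(F\) with \(|d_F| \leq D\). The averaged Colmez formula \cite{AGHMP,YZ} and Bost's lower bound, combined as in \cite[\S3]{Tsi}, bound the Faltings height of such a factor by \(O(\log|d_F| + |L'/L(1,\chi)|)\). Here \(\chi\) is the quadratic character of \(F\) over its maximal real subfield. The function \(L(s,\chi)\) has \(O(\log|d_F|)\) zeros with \(|s-1| \leq 1\), and by Remark~\ref{rmk:halfplane} none with \(|s-1| < 1/8\). The partial fraction expansion gives \(L'/L(1,\chi) \ll \log|d_F|\). The isogeny inequality and the comparison of heights in \cite{Fal} yield \(h(x) \ll \log D\).

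(b) By Remark~\ref{rmk:halfplane}, the explicit formula of Lagarias and Odlyzko \cite[Theorem~7.1]{LO} gives the Chebotarev theorem, weighted by \(\log p\), with error term \(O(y^{7/8}\log y \,\log(y|d_M|))\).
\end{proof}

We also need the standard bounds of real algebraic geometry.

\begin{lemma}[{\cite[Chapters 13 and 14]{BPR}}] \label{lem:real}
Consider polynomials over \(\IZ\) of small logarithmic height in a bounded number of real variables.
\begin{enumerate}[(a)]
    \item If a finite subset of \(\IR\) is defined by a first-order formula in such polynomials of small degree, then \(\log(1+|c|)\) is small for all its elements \(c\).
    \item A nonempty semialgebraic set defined by such polynomials of bounded degree contains a low point. Each connected component of the nonvanishing locus of such a polynomial contains a low rational point. \qed
\end{enumerate}
\end{lemma}

Finally, we recall the reciprocity law. Let \(M\) be a Galois number field containing \(k\) and the entries of \(P\). Each \(\sigma \in \Gal(\Qbar/M)\) acts at all levels by \(\sigma[z,a] = [z,ta]\), for some \(t \in T(\Af)\). At a given level, \(t\) can be chosen trivial at any prescribed prime. If \(p\) splits completely in \(M\), we choose an embedding \(M \subset \IQ_p\) and put \(t_p \coloneqq \mu(p) \in T(\IQ_p)\). Then there is \(\sigma_p \in \Gal(\Qbar/M)\) with
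\begin{equation} \label{eq:reciprocity}
    \sigma_p[z,a] = [z,t_pa].
\end{equation}
The same statements hold in every Shimura subvariety whose datum contains \(z\).

\subsection{The minimal subvariety} \label{subsec:minimal}
Let \(w\) be the least integer such that, along some infinite subsequence, \(x\) lies on a closed \(k\)-irreducible subvariety \(V \subset X\) of dimension \(w\) and small degree. We pass to this subsequence and fix \(V\).

\begin{lemma} \label{lem:minimal}
We have \(w \geq 1\). Every form over \(k\) of small degree which vanishes at \(x\) vanishes on \(V\). Moreover, \(V \subset B\) and \(x\) is a smooth point of \(V\).
\end{lemma}
\begin{proof}
The first claim holds because \(d(x)\) is not small, and the second follows from Bézout's theorem and minimality. Apply it to the equations of \(B\), and to the Jacobian minors of the equations of \(V\) of degree \(\deg V\).
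\end{proof}

\begin{proposition} \label{prop:special}
The geometric components of \(V\) are special subvarieties.
\end{proposition}
\begin{proof}
Each component contains a conjugate of \(x\), so it suffices to treat the one through \(x\). Let \(M\) be the Galois closure of \(k(P)\). By Lemma~\ref{lem:input}, there is a small prime \(p\), split in \(M\), such that \(P\) is integral at \(p\) and \(K \supset \GSp_{2g}(\IZ_p)\). Put \(t = t_p\). As \(t\) and \(pt^{-1}\) are integral, \(K_t \coloneqq K \cap tKt^{-1}\) has index at most \(p^{4g^2}\) in \(K\). The finite étale maps
\[
    \pi_1,\pi_2 \colon \Sh_{K_t} \to \Sh_K, \qquad \pi_1[y,a] = [y,a], \quad \pi_2[y,a] = [y,at],
\]
are defined over \(\IQ\), and both pull back the Hodge bundle to the Hodge bundle. By Bézout's theorem, the components of \(\pi_1^{-1}V \cap \pi_2^{-1}V\) have small total degree. By \eqref{eq:reciprocity} this intersection contains \([z,1]\). The image under \(\pi_1\) of a \(k\)-component through \([z,1]\) contains \(x\), so this component has dimension \(w\). As both \(\pi_i^{-1}V\) are smooth of dimension \(w\) at \([z,1]\), they coincide near this point, hence near its conjugates \([z,t^j]\). In other words, the germ at \(z\) of
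\[
    V_j \coloneqq \{y \in \fH_g \mid [y,t^j] \in V\}
\]
does not depend on \(j\).

The class group of \(T\) is finite, so \(t^j = \gamma u\) for some \(j \geq 1\), \(\gamma \in T(\IQ)\) and \(u \in K \cap T(\Af)\). Then \(V_j = \gamma V_0\), so \(\gamma\) preserves the germ of \(V_0\). Replacing \(j\) by a multiple, we may assume that the Zariski closure \(T_0\) of \(\gamma^\IZ\) is connected. A character of \(T\) which is trivial on \(T_0\) takes \(t\) to a \(p\)-adic unit, so it is trivial on \(\mu\). Since \(T_0\) is defined over \(\IQ\), we get \(T_0 = T\).

Consequently, the powers of \(\gamma\) are dense in the compact torus \((T/\mathbb G_m)(\IR)\), which acts on \(\fH_g\) by isometries fixing \(z\). This torus therefore preserves the intersection of \(V_0\) with a small ball about \(z\). In the Harish-Chandra realization centered at \(z\), it contains the multiplications by complex numbers of modulus \(1\). A smooth complex germ invariant under these is linear. So the preimage in \(\fH_g\) of our component has an irreducible component which is a linear section. By \cite[Theorem~1.2]{UY11}, our component is weakly special. It contains a special point, so it is special \cite[I, Theorem~4.3]{Moo}.
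\end{proof}

If \(V \cap Z\) were empty, the component of \(V\) through \(x\) would satisfy the conclusion of Theorem~\ref{thm:main}. Hence \(V \cap Z \neq \emptyset\), and we must derive a contradiction.

\subsection{The height of the Mumford--Tate group} \label{subsec:heights}
Let \(W\) be the geometric component of \(V\) through \(x\), and \(\Wt\) the component through \(z\) of its preimage in \(\fH_g\). Let \(G \supset T\) be the generic Mumford--Tate group of \(\Wt\), with Lie algebra \(\fg\). Then \(\Wt = G(\IR)^+z\), \(G = T\cdot G^{\mathrm{der}}\), and \(\mu\) is nontrivial in every \(\IQ\)-simple factor of \(G^{\mathrm{ad}}\). The subscript \(+\) denotes the elements mapping to the identity component of the real adjoint group. Put
\[
    K_G \coloneqq K \cap G(\Af), \qquad \Gamma_W \coloneqq G(\IQ)_+ \cap K, \qquad W_0 \coloneqq \Gamma_W \backslash \Wt.
\]
Thus \(W_0\) is the connected component of \([z,1]\) in the Shimura variety \(\Sh_{K_G}(G)\).

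\begin{lemma}[{cf. \cite[Lemma~2.2]{UY14}}] \label{lem:rigid}
If \(\gamma \in \GSp_{2g}(\IQ)\) preserves \(\Wt\) and lies in \(G(\Af)KG(\Af)\), then \(\gamma \in G(\IQ)\). Hence \(W_0 \to W\) is birational, and an element of \(\Gal(\Qbar/M)\) which preserves \(W\) preserves \(W_0\).
\end{lemma}
\begin{proof}
The element \(\gamma\) lies in the normalizer \(\mathcal N\) of \(G\). Its image \(\bar\gamma\) in \(\mathcal N/G\) is also the image of some \(u \in K \cap \mathcal N(\Af)\), and of an element of \(\mathcal N(\IR)\) fixing \(z\). As \(G\) contains the scalars, \(\bar\gamma\) generates a group which is bounded at all places, so it has finite order. In a faithful representation of \(\mathcal N/G\), its eigenvalues belong to the group generated by the eigenvalues of \(u_q\), for each prime \(q\). Since \(u \equiv 1 \bmod n\) with \(n \geq 3\), this group is torsion-free for some \(q\). So \(\bar\gamma = 1\).

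Suppose that \([y,t] = [y',1]\) in \(\Sh_K\), with \(t \in T(\Af)\), \(y, y' \in \Wt\) and \(y\) very general. Then \(y' = \gamma y\) for some \(\gamma \in Kt^{-1}\) preserving \(\Wt\), so the equality holds in \(\Sh_{K_G}(G)\). Taking \(t = 1\), and then \(t\) as in the reciprocity law, gives the last two claims.
\end{proof}

\begin{proposition} \label{prop:low}
After replacing \(x\) by a conjugate over \(k\), the Lie algebra \(\fg\) is low, and \(\Wt\) contains a special point \(z'\) lying over \(Z\) whose Hodge projector \(P'\) is low.
\end{proposition}
\begin{proof}
\emph{Step 1: equations.} The variety \(V\) is cut out by the forms over \(k\) of degree \(\deg V\) which vanish on it. By Lemma~\ref{lem:minimal}, these are the forms vanishing at all conjugates of \(x\). They solve a linear system of small size whose coefficients have small logarithmic height. By Cramer's rule, \(V\) has equations over \(k\) of small degree and small logarithmic height.

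\emph{Step 2: a compact core.} Fix forms \(C_j\) over \(k\) of a common degree \(d_0\) which cut out the boundary of the Satake compactification. The function
\[
    \varphi \coloneqq \Big(\sum |F_i|^2\Big)^{d_0} \Big/ \sum |C_j|^2
\]
on \(X(\IC)\) is smooth, proper, semialgebraic and bounded away from \(0\). By Proposition~\ref{prop:special} and Lemma~\ref{lem:rigid}, the normalization of \(V_\IC\) is smooth and immersed in \(X\). Its tangent spaces are the limits of tangent spaces at smooth points of \(V\). So the set of critical values of \(\varphi\) on the normalization is defined by a formula as in Lemma~\ref{lem:real}(a), and it is finite by Sard's theorem. The minimum of \(\varphi\) on \(V \cap Z\) is defined by such a formula too. All these values are thus less than some \(R\) with \(\log R\) small.

By the product formula, the average of \(\log\varphi\) over the conjugates of \(x\) is \(O(h(x)+1)\). The conjugates are equally distributed among the components of \(V\), so each component contains one at which \(\log\varphi\) is small. Enlarging \(R\) and replacing \(x\), we may assume that the set \(W_R \coloneqq \{\varphi \leq R\} \subset W_0\) contains \([z,1]\) and a point over \(Z\). By Morse theory, \(W_R\) is a deformation retract of \(W_0\). Its preimage in \(\Wt\) is therefore connected.

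\emph{Step 3: generators.} The \(C_j\) are cusp forms. At each cusp, we have \(\max|F_i(\tau)| \gg 1\) and \(C_j(\tau) \ll \exp(-c \operatorname{tr}\operatorname{Im}\tau)\) on Siegel's fundamental domain. So \(\varphi \leq R\) forces \(\operatorname{tr}\operatorname{Im}\tau \ll \log R\). It follows that \(\{\varphi \leq R\} \subset X\) is covered by a ball of radius \(r\) about a fixed base point of \(\fH_g\), with \(e^r\) small.

Only \(e^{O(r+1)}\) elements of \(\Gamma\) move the base point by at most \(2r+2\). Hence a unit ball in \(W_0\) centered in \(W_R\) has volume at least \(e^{-O(r+1)}\). The volume of \(W_0\) is \(O(\deg W)\) by \cite{Mum}. Thus a maximal \(2\)-separated subset of \(W_R\) has small cardinality.

Join two points of its preimage in \(\Wt\) if their distance is at most \(4\). This gives a connected graph, on whose vertices \(\Gamma_W\) acts with a small number of orbits. Therefore \(\Gamma_W\) is generated by elements which move \(z\) by a small distance, and some \(z_1 \in \Wt\) over \(Z\) lies at a small distance from \(z\). Since \(z\) is within \(O(\log D)\) of the base point, the generators are low.

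By the Borel density theorem, the smallest \(\Gamma_W\)-stable subspace of \(\fg\) containing \(\mathfrak t\) is an ideal, so it is \(\fg\). It is obtained from \(\mathfrak t\) by applying generators a bounded number of times. Hence \(\fg\) is low.

\emph{Step 4: the special point.} Take a component through \(z_1\) of the preimage of \(Z\), and let \(\mathfrak z\) be the Lie algebra of its generic Mumford--Tate group. There are finitely many possibilities for \(\mathfrak z\) up to \(\Gamma\)-conjugacy. So the orthogonal projector \(\mathfrak{gl}_{2g} \to \mathfrak z\) for the trace form has bounded denominator. As \(\mathfrak z\) is stable under taking adjoints for the Hodge metric at \(z_1\), this projector has norm \(1\) for that metric. Since \(z_1\) is at a small distance from the base point, \(\mathfrak z\) is low.

The algebra \(\fg' \coloneqq \fg \cap \mathfrak z\) is low and stable under adjoints. It is the Lie algebra of a connected reductive group \(G'\) through which the Hodge structure \(z_1\) factors. Let \(\mathfrak c\) be the Lie algebra of a maximal torus of \(G'_\IR\) through which \(z_1\) factors. By Lemma~\ref{lem:real}(b), a connected component of the regular semisimple locus of \(\fg'_\IR\) which meets \(\mathfrak c\) contains a low rational element. Its centralizer \(\mathfrak c'\) is a low rational Cartan subalgebra, and \(\mathfrak c'_\IR = a\mathfrak ca^{-1}\) with \(a \in G'(\IR)^+\). The point \(z' \coloneqq az_1\) lies in \(\Wt\) and over \(Z\), and it factors through a rational torus. Its projector is a sum of projectors onto weight spaces of \(\mathfrak c'\), so it is low.
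\end{proof}

Let \(T'\) be the Mumford--Tate torus of \(z'\), and \(\mu'\) its Hodge cocharacter.

\begin{corollary} \label{cor:good}
There are a Galois number field \(M \supset k(P,P')\) of bounded degree with \(\log|d_M|\) small, and a set of primes \(S_0\) of small cardinality, such that the following holds for \(q \notin S_0\). The prime \(q\) is unramified in \(M\), the conjugates of \(P\) and \(P'\) are integral at \(q\), and the closures of \(G\), \(T\), \(T'\) in \(\GL_{2g}\) are reductive over \(\IZ_q\). They are split if \(q\) splits in \(M\).
\end{corollary}
\begin{proof}
A maximal torus of \(G_{\Qbar}\) is generated by cocharacters with weights \(0\) and \(1\). This leaves finitely many possibilities for the root datum and the weights. So \(G_{\Qbar}\) is conjugate in \(\GL_{2g}\) to one of finitely many split groups \(G_0\) over \(\IQ\), and the closure of \(G_0\) is reductive outside a fixed finite set of primes. By Lemma~\ref{lem:real}(b), there is a low conjugating matrix \(u\). Let \(M\) be the Galois closure of \(k(P,P',u)\). Put in \(S_0\) the fixed set, the ramified primes, and the primes in the denominators of \(P,P',u,u^{-1}\). Closures commute with flat base change, which gives the claim for \(G\). For the tori, note that commuting integral projectors are simultaneously diagonalizable over a local ring.
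\end{proof}

We enlarge \(S_0\) so that it contains \(2\), the set \(S(x)\), the primes excluded in \S\ref{subsec:conventions}, and the primes \(q\) with \(K \not\supset \GSp_{2g}(\IZ_q)\).

\subsection{The superspecial genus} \label{subsec:genus}
By Lemma~\ref{lem:input}, there are a small prime \(\ell \notin S_0\) and an embedding \(\Qbar \subset \Qbar_\ell\) under which Frobenius induces complex conjugation on \(M\). Let \(\cO\) be the ring of Witt vectors of \(\overline\IF_\ell\), with Frobenius \(\Fr\). Then
\begin{equation} \label{eq:frobenius}
    \Fr(P) = 1-P, \qquad \Fr(P') = 1-P'.
\end{equation}

For an open subgroup \(U = G(\IZ_\ell)U^\ell\) of \(K_G\), let \(\cS_U\) be Kisin's model of \(\Sh_U(G)\) over \(\cO\) \cite{Kis10}. It is smooth, it is finite over the Siegel moduli scheme, and \(G(\Af^\ell)\) acts on the tower of the \(\cS_U\). The Dieudonné module of a point of \(\cS_U(\overline\IF_\ell)\) carries crystalline tensors. It can be identified, compatibly with the tensors defining \(G\), with the dual of \(\cO^{2g}\). Its Frobenius then becomes \(b\Fr\), with \(b \in G(\cO)\Fr(\mu)(\ell)^{-1}G(\cO)\) (see \cite[\S1.1]{HowP}).

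\begin{lemma} \label{lem:dieudonne}
The conjugates over \(M\) of \([z,1]\) and \([z',1]\) extend to points of \(\cS_U(\cO)\). Their reductions are basic and superspecial, and their Dieudonné modules with tensors are all isomorphic.
\end{lemma}
\begin{proof}
By the reciprocity law and Corollary~\ref{cor:good}, these points are defined over fields unramified at \(\ell\). They extend because CM abelian varieties have potentially good reduction. The conjugates are Hecke translates prime to \(\ell\), so it suffices to compare \([z,1]\) and \([z',1]\).

Apply the description above to the Shimura datum \((T,z)\), choosing tensors which include those of \(G\). We get \(b \in T(\cO)\Fr(\mu)(\ell)^{-1}\). By Lang's theorem and \eqref{eq:frobenius}, we may take
\[
    b = \Fr(\mu)(\ell)^{-1} = \ell^{-1}\mu(\ell), \quad \text{and likewise} \quad b' = \ell^{-1}\mu'(\ell).
\]
Since \(b\Fr(b) = \ell^{-1}\), the reduction is basic and superspecial. The cocharacters \(\mu\) and \(\mu'\) are conjugate in the generic fiber of \(G\), hence under \(G(\cO)\). By \eqref{eq:frobenius}, the scheme \(\{a \in G \mid aPa^{-1} = P'\}\) descends to \(\IZ_\ell\). It is a torsor under the centralizer of \(P\), which is reductive with connected fibers. By Lang's theorem and Hensel's lemma it has a \(\IZ_\ell\)-point \(a\), and then \(b' = ab\Fr(a)^{-1}\).
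\end{proof}

Let \(\Sigma_U \subset \cS_U(\overline\IF_\ell)\) be the set of points with this Dieudonné module with tensors. We use the uniformization theorem of Kim and Howard--Pappas \cite[Theorem~A]{HowP}, which rests on \cite{Kis17}. It gives an inner form \(I\) of \(G\) over \(\IQ\) such that \(I(\IR)\) is compact modulo its center, \(I(\Af^\ell) = G(\Af^\ell)\), and \(I(\IQ_\ell)\) is the centralizer of \(b\Fr\) in \(G(\cO[1/\ell])\). These identifications are compatible with the inner twisting \cite[Corollary~2.3.5]{Kis17}. The basic points of \(\cS_U\) form the set
\[
    I(\IQ) \backslash \big( X(b) \times G(\Af^\ell)/U^\ell \big), \qquad X(b) \subset G(\cO[1/\ell])/G(\cO),
\]
equivariantly for \(G(\Af^\ell)\). Here \(X(b)\) is the affine Deligne--Lusztig set, \((1,1)\) is the reduction of \([z,1]\), and the point \(aG(\cO)\) has Frobenius \(a^{-1}b\Fr(a)\Fr\). The points of \(\Sigma_U\) are those with \(a \in I(\IQ_\ell)G(\cO)\), so
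\[
    \Sigma_U = \Omega/U_I, \qquad \Omega \coloneqq I(\IQ)\backslash I(\Af), \qquad U_I \coloneqq (I(\IQ_\ell) \cap G(\cO))\,U^\ell.
\]
This is the set of classes in a genus for the definite group \(I\). The space \(\Omega\) is compact, and \(U_I\) acts freely on it because \(n \geq 3\). So all classes have the same mass.

Let \(G^+\) and \(I^+\) be the images in \(G(\Af)\) and \(I(\Af)\) of the adelic points of the simply connected groups \(G^\scn\) and \(I^\scn\). We call the orbits of \(I^+(K_G)_I\) on \(\Omega\) the \emph{spinor genera}. They form a finite abelian group, and each contains the same number \(m\) of points of \(\Sigma_{K_G}\).

\begin{lemma} \label{lem:spinor}
Two points of \(\Sigma_{K_G}\) lie in the same spinor genus if and only if they lie on the same connected component of \(\cS_{K_G}\). The number \(m\) is small.
\end{lemma}
\begin{proof}
The abelian cohomology group \(H^0_{\mathrm{ab}}(F)\) of \(G\) over a field \(F\) depends only on the map between the centers of \(G^\scn\) and \(G\), so it is the same for \(I\). For \(J \in \{G,I\}\) there is an exact sequence \cite{Brv}
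\[
    J^\scn(F) \to J(F) \to H^0_{\mathrm{ab}}(F) \to H^1(F,J^\scn).
\]
The last term is trivial for \(F = \IQ_q\), which identifies \(G(\Af)/G^+\) with \(I(\Af)/I^+\). Both \(G(\IR)_+\) and \(I(\IR)\) are generated by the center and the image of the simply connected group. By the Hasse principle for \(J^\scn\), the groups \(G(\IQ)_+\) and \(I(\IQ)\) have the same image in \(H^0_{\mathrm{ab}}(\IQ)\), namely the classes which come from the center over \(\IR\).

Let \(T_1\) be a maximal torus over \(\IZ_\ell\) of the centralizer of \(P\). Then \(T_1(\IZ_\ell) \subset I(\IQ_\ell) \cap G(\cO)\), and by Lang's theorem \(T_1(\IZ_\ell)\) and \(G(\IZ_\ell)\) have the same image in \(H^0_{\mathrm{ab}}(\IQ_\ell)\). Therefore the group of spinor genera is a quotient of
\[
    \pi_0(\cS_{K_G}) = G(\Af)/G(\IQ)_+G^+K_G.
\]
The group \(G(\Af^\ell)\) surjects onto the latter \cite[Lemma~2.2.6]{Kis10}. By weak approximation for \(I^\scn\) at \(\ell\), every point of \(\Sigma_{K_G}\) is thus represented by some \(a \in G(\Af^\ell)\), and the points of its spinor genus are represented by \(a(G^+ \cap G(\Af^\ell))\). The point represented by \(a\) is the reduction of \([z,a]\), so its component is the class of \(a\). This proves the first claim.

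The Siegel moduli scheme of level \(K\) has \(\ell^{O(1)}\) superspecial points. It remains to bound the fiber over one of them in the component with generic fiber \(W_0\). Choose \(w\) hyperplanes over \(\cO\) through that point, such that the points of the fiber are isolated in the special fiber of their intersection with the component. By Krull's theorem, each of them is the specialization of an isolated point of the generic intersection. By Lemma~\ref{lem:rigid}, there are at most \(\deg W\) of these. Hence \(m \leq \ell^{O(1)}\deg W\).
\end{proof}

\subsection{The mass of the free classes} \label{subsec:mass}
The group \(I(\Af)\) acts on \(L^2(\Omega)\) by right translation. Let \(L^2_0\) be the orthogonal complement of the \(I^+\)-invariant functions.

\begin{lemma}[cf. \cite{COU}] \label{lem:decay}
Let \(p \notin S_0\) split in \(M\). If \(f,f' \in L^2_0\) are fixed by \(G(\IZ_p)\), then
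\[
    |\langle t_pf,f' \rangle| \leq 2p^{-1/4}\|f\|\,\|f'\|.
\]
\end{lemma}
\begin{proof}
The space \(L^2_0\) is an orthogonal sum of \(I(\Af)\)-stable subspaces, on each of which \(J(\Af)\) has no invariant vector, for some \(\IQ\)-simple factor \(J\) of \(I^\scn\). We may work in one summand. Choose a simple factor \(J'\) of the split group \(J_{\IQ_p}\) with a root \(\alpha\) such that \(\langle\alpha,\mu\rangle = 1\). By strong approximation, \(J'(\IQ_p)\) has no invariant vector either.

Restrict to the group \(\SL_2(\IQ_p)\) attached to \(\alpha\). The vectors \(f'\) and \(t_pf\) are fixed by the stabilizers of two adjacent vertices of its tree. In a spherical representation with Satake parameters \(p^{\pm\nu}\), unit vectors fixed by these two groups have inner product of absolute value
\[
    |p^\nu + p^{-\nu}|\,\sqrt p/(p+1).
\]
Only parameters with \(|{\operatorname{Re}\nu}| \leq 1/4\) occur. If \(J'\) has rank at least \(2\), this follows from \cite{Oh}. If it has rank \(1\), then \(J\) is the group of norm \(1\) elements of a quaternion algebra, and it follows from the Jacquet--Langlands correspondence and the bound of Gelbart and Jacquet \cite{GJ}.
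\end{proof}

Let \(s\) be the least integer with
\begin{equation} \label{eq:s}
    2^{s/2} \geq m^3(h(x)+1)^w\log D.
\end{equation}
Then \(2^s\) is small. By Lemma~\ref{lem:input}, we can choose distinct primes \(p_1,\dots,p_s \notin S_0\) which split in \(M\), exceed \(2^{4s+4}\), and lie below a small bound. Write \(t_j = t_{p_j}\). For \(A \subset \{1,\dots,s\}\) put \(t_A = \prod_{j \in A}t_j\) and \(\sigma_A = \prod_{j \in A}\sigma_{p_j}\). Finally, put
\[
    U \coloneqq K_G \cap \bigcap_{j} t_jK_Gt_j^{-1}, \qquad e \coloneqq [K_G:U].
\]
The index \(e \leq \prod p_j^{4g^2}\) is small, and each spinor genus contains \(me\) points of \(\Sigma_U\).

\begin{definition}
A class \(y \in \Sigma_U\) is \emph{free} if none of the \(2^s\) points \(yt_A \in \Sigma_{K_G}\) maps into the closure of \(Z\).
\end{definition}

\begin{proposition} \label{prop:mass}
Let \(\sigma \in \Gal(\Qbar/M)\). The reduction of \(\sigma[z,1]\) in \(\Sigma_U\) is free, and its spinor genus \(\Theta\) contains at most \(2^{1-s}m^3e\) free classes.
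\end{proposition}
\begin{proof}
By \eqref{eq:reciprocity}, the translate of \(\sigma[z,1]\) by \(t_A\) is \(\sigma\sigma_A[z,1]\), which maps to a conjugate of \(x\). The first claim follows because \(\ell \notin S(x)\).

Normalize the measure so that each spinor genus has mass \(1\). Let \(f\) be the characteristic function on \(\Omega\) of the points of \(\Sigma_{K_G}\) which map into the closure of \(Z\). The points \(\sigma\sigma_A[z,1]\) and \(\sigma\sigma_A[z',1]\) lie on the same component, and the second lies over \(Z\). By Lemmas~\ref{lem:dieudonne} and~\ref{lem:spinor}, both reduce into \(\Theta t_A\). So the mean \(c_A\) of \(f\) on \(\Theta t_A\) is at least \(1/m\).

Define \(f_A(y) = f(yt_A) - c_A\) for \(y \in \Theta\), and \(f_A = 0\) elsewhere. Then \(f_A \in L^2_0\) and \(\|f_A\| \leq 1\). If \(j \in A \setminus A'\), the functions \(t_j^{-1}f_A\) and \(f_{A'}\) are fixed by \(G(\IZ_{p_j})\). By Lemma~\ref{lem:decay}, \(|\langle f_A,f_{A'}\rangle| \leq 2^{-s}\) whenever \(A \neq A'\). Therefore
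\[
    \Big\|\sum_A f_A\Big\|^2 \leq 2^s + 2^{2s}\cdot 2^{-s} = 2^{s+1}.
\]
On a free class of \(\Theta\) we have \(\sum_A f_A \leq -2^s/m\). Hence the free classes of \(\Theta\) have total mass at most \(2^{1-s}m^2\), and each has mass \(1/(me)\).
\end{proof}

\subsection{Finiteness} \label{subsec:finiteness}
Let \(W_1\) be the preimage of \(W_0\) in \(\Sh_U(G)\). The set \(K_G/U\) is a product of flag varieties over the fields \(\IF_{p_j}\). By strong approximation for \(G^\scn\), the group \(\Gamma_W\) acts transitively on it, so \(W_1\) is connected. By Lemma~\ref{lem:rigid}, it is defined over an extension \(M_1/M\) of degree at most \(\deg V\). On \(W_1\) and its conjugates over \(M\), consider the finite map
\[
    \psi \colon y \mapsto (y, yt_1,\dots,yt_s) \in X^{s+1},
\]
followed by the Segre embedding. It extends to the models over \(\cO\).

\begin{lemma} \label{lem:degree}
The variety \(\psi(W_1)\) has degree \(\delta \coloneqq (s+1)^we\deg W\), which is small.
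\end{lemma}
\begin{proof}
All \(s+1\) coordinates of \(\psi\) pull back the Hodge bundle to the Hodge bundle, so it suffices to show that \(\psi\) is birational onto its image. Put \(t_0 = 1\). Suppose that \(y, y' \in \Wt\) have the same image, with \(y\) very general. Then \(y' = \gamma_jy\) for \(0 \leq j \leq s\), where \(\gamma_j \in G(\IQ) \cap t_jKt_j^{-1}\) by Lemma~\ref{lem:rigid}. The element \(\gamma_0^{-1}\gamma_j\) fixes a Hodge generic point, so it is central in \(G\). Thus \(\gamma_0\) and \(\gamma_j\) commute, and the powers of \(\gamma_0^{-1}\gamma_j\) are bounded at all places. This element has finite order and is congruent to \(1\) modulo \(n\), so it is trivial. Hence \(\gamma_0 \in U\).
\end{proof}

\begin{proposition} \label{prop:determinant}
There is a form of degree \(\delta-1\) over \(M_1\) which vanishes at \(\psi[z,1]\) but not on \(\psi(W_1)\).
\end{proposition}
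\begin{proof}
A general projection maps \(\psi(W_1)\) birationally to a hypersurface of degree \(\delta\) in \(\IP^{w+1}\). So there are
\[
    Q \coloneqq \binom{\delta+w}{w+1} \geq \frac{\delta^{w+1}}{(w+1)!}
\]
monomials \(\phi_1,\dots,\phi_Q\) of degree \(\delta-1\) which are linearly independent on \(\psi(W_1)\). If the proposition fails, there are conjugates \(y_1,\dots,y_Q \in W_1\) of \([z,1]\) over \(M_1\) with
\[
    \Delta \coloneqq \det\big(\phi_i(\psi(y_j))\big) \neq 0.
\]
For a place \(v\), let \(\|\Delta\|_v\) be \(|\Delta|_v\) divided by \(\prod_j\|\psi(y_j)\|_v^{\delta-1}\), where we use the maximum norm on homogeneous coordinates. Then \(\|\Delta\|_v \leq 1\) at finite places and \(\|\Delta\|_v \leq Q!\) at infinite places.

Put \(\nu \coloneqq 2^{1-s}m^3e\) and \(r \coloneqq \lfloor (Q/2\nu)^{1/w} \rfloor\). Let \(v\) lie above the chosen prime of \(M\) over \(\ell\), with \(|\ell|_v = \ell^{-1}\). We claim that
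\begin{equation} \label{eq:divisibility}
    \|\Delta\|_v \leq \ell^{-rQ/2}.
\end{equation}
The place \(v\) is obtained from the chosen embedding by some \(\sigma \in \Gal(\Qbar/M)\). The points \(\sigma y_j \in \cS_U(\cO)\) lie on one component. By Lemma~\ref{lem:spinor} and Proposition~\ref{prop:mass}, they have at most \(\nu\) distinct reductions. At each reduction the completed local ring is \(\cO[[u_1,\dots,u_w]]\), and an \(\cO\)-point has coordinates \(u_i \in \ell\cO\). Dehomogenize by a coordinate which is a unit there, and expand modulo \((u_1,\dots,u_w)^r\). This maps \(\bigoplus\cO\phi_i\) to a free module of rank at most \(\nu r^w \leq Q/2\). The kernel is a direct summand of rank at least \(Q/2\), and its elements take values in \(\ell^r\cO\) at all \(\sigma y_j\). This proves \eqref{eq:divisibility}.

These places have total weight at least \(1/[M:\IQ]\) in the product formula, and each \(\psi(y_j)\) has height \((s+1)h(x)\). Hence
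\[
    \frac{rQ\log\ell}{2[M:\IQ]} \leq \log Q! + Q\delta(s+1)h(x).
\]
As \(\log Q \ll \delta\), we get \(r+1 \ll \delta(s+1)(h(x)+1)\). On the other hand, \(e \leq \delta\) gives \(r+1 \gg \delta(2^s/m^3)^{1/w}\). Therefore
\[
    2^s \ll m^3(s+1)^w(h(x)+1)^w.
\]
By \eqref{eq:s}, this implies \(2^{s/2}\log D \ll (s+1)^w\), which is false for large \(D\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The form of Proposition~\ref{prop:determinant} cuts out on \(\psi(W_1)\) a subvariety of dimension \(w-1\) and degree at most \(\delta^2\). Its image under the first projection, which is finite on \(\psi(W_1)\), contains \(x\) and has degree at most \(\delta^2\). The union of the conjugates of this image over \(k\) has degree at most \([M_1:k]\delta^2\), which is small. This contradicts the minimality of \(w\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:curves}]
Let \(B \subset \mathcal A_g\) be the closure of the locus of Jacobians, and \(Z\) the locus of products of principally polarized abelian varieties. Then \(B \setminus Z\) is the locus of Jacobians of smooth curves. A CM Jacobian has potentially good reduction, so the stable reduction of the curve is of compact type. It is singular exactly when the Jacobian reduces into the closure of \(Z\). Thus \(S(x)\) is the set of primes at which the curve does not have potentially good reduction. Now apply Theorem~\ref{thm:main}, Torelli's theorem, and the observation preceding Theorem~\ref{thm:main}.
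\end{proof}

\section{Enriques surfaces with complex multiplication} \label{sec:enriques}

We prove Theorem~\ref{thm:heegner} in \S\ref{subsec:heegner}. In \S\ref{subsec:enriques} we translate good reduction into integrality and prove Theorem~\ref{thm:enriques}. Throughout, \(X = \Gamma\backslash\cD\) and \(Z\) is a Heegner divisor, as in the introduction. The variety \(X\) is of abelian type by the Kuga--Satake construction.

\subsection{Special subvarieties avoiding a Heegner divisor} \label{subsec:heegner}
Let \(W \subset X\) be special of positive dimension, and let \(\Wt \subset \cD\) be a component of its preimage. Let \(N \subset L \otimes \IQ\) be the transcendental part of the Hodge structure at a very general point of \(\Wt\). By Zarhin's theorem \cite{Zar}, its endomorphism algebra is a totally real field \(F\) or a CM extension of such a field. Accordingly, its Hodge group is \(\Res_{F/\IQ}\SO(N)\) or \(\Res_{F/\IQ}\mathrm U(N)\).

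One eigenspace \(N_0\) of \(F\) in \(N \otimes \IR\) has signature \((2,a)\), with \(a \geq 1\), and the others are negative definite. In the orthogonal case, \(\Wt\) is the space \(\cD(N_0)\) of positive planes in \(N_0\). In the unitary case, it consists of those planes which are complex lines.

\begin{proposition} \label{prop:maximal}
Only finitely many special subvarieties of positive dimension are maximal among those disjoint from \(Z\). All of them are of orthogonal type.
\end{proposition}
\begin{proof}
Let \(v_0\) be the projection to \(N_0\) of a vector \(v \in L\). In both cases, \(v^\perp\) meets \(\Wt\) if and only if \(v_0 = 0\) or \(v_0^2 < 0\). So if \(W\) avoids \(Z\), then so does the image of \(\cD(N_0)\), which is special. This proves the second claim.

Suppose that there are infinitely many maximal subvarieties \(W_i\), with Hodge groups \(H_i\) and eigenspaces \(N_i\). We may assume that \(N_i = g_iN_1\), with \(g_i \in \mathcal G \coloneqq \SO(L \otimes \IR)^+\). Put \(\Gamma' = \Gamma \cap \mathcal G\). The groups \(H_i\) are semisimple, so the \(W_i\) are strongly special in the sense of Clozel and Ullmo. We use the theorem of Mozes and Shah \cite{MS} as it is applied in \cite[\S\S3--4]{CU}. After passing to a subsequence and translating by \(\Gamma'\), the homogeneous measures on \(\Gamma'\backslash\Gamma'H_i(\IR)^+g_i\) converge to the homogeneous measure on an orbit \(\Gamma'\backslash\Gamma'H(\IR)^+g\), and we can take \(g_i \to g\). The group \(H\) is semisimple, contains the \(H_i\), and is the generic Hodge group of a special subvariety \(W_\infty\) containing the \(W_i\).

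By Zarhin's theorem, \(W_\infty\) is of orthogonal type, with eigenspace \(N_\infty \supset N_i\). The group \(H(\IR)^+\) is transitive on the subspaces of \(N_\infty\) with the signature of \(N_1\). By the convergence, every such subspace is a limit of \(\Gamma'\)-translates of the \(N_i\).

By maximality, \(W_\infty\) meets \(Z\), and it is not contained in \(Z\). So some vector \(v\) whose hyperplane lies over \(Z\) has a projection to \(N_\infty\) of negative square. Choose a subspace as above which contains this projection. The projection of \(v\) to any nearby subspace has negative square, so \(W_i\) meets \(Z\) for large \(i\), a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:heegner}]
Let \(E\) be the union of the subvarieties in Proposition~\ref{prop:maximal}, and apply Theorem~\ref{thm:main} with \(B = X\).
\end{proof}

\begin{lemma} \label{lem:affine}
Suppose that \(X \setminus Z\) is quasi-affine. Then each component \(W\) of \(E\) is the image of a modular curve or of a product of two modular curves, and the transcendental lattice of every point of \(W\) has rank at most \(4\).
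\end{lemma}
\begin{proof}
The variety \(W\) carries nonconstant regular functions. So the Baily--Borel compactification of its normalization has a nonempty boundary of codimension \(1\). If \(F \neq \IQ\), then \(N\) is anisotropic over \(F\) and \(W\) is compact. Hence \(F = \IQ\) and \(\dim W = a\). The boundary consists of points and curves, which come from isotropic lines and planes in \(N\). Thus \(a \leq 2\) and \(N\) has an isotropic subspace of dimension \(a\), so \(\SO(N)\) is isogenous to \(\SL_2^a\). Finally, \(N\) has dimension \(a+2\) and contains the transcendental lattice of each point of \(\Wt\).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:enriques}} \label{subsec:enriques}
Take \(L = \mathbf\Lambda^-\), \(\Gamma = \mathrm O^+(L)\), and let \(Z\) be defined by the vectors of square \(-2\). By the theorems of Horikawa and Namikawa \cite{Nam}, the period map identifies isomorphism classes of complex Enriques surfaces with points of \(X \setminus Z\). A point is special if and only if the K3 cover has CM. Borcherds \cite{Bor} showed that \(X \setminus Z\) is quasi-affine.

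\begin{lemma} \label{lem:reduction}
There is a finite set of primes \(S_1\) with the following property. If an Enriques surface \(Y\) over \(\Qbar\), with period point \(x\), has potentially good reduction at \(\ell \notin S_1\), then \(\ell \notin S(x)\).
\end{lemma}
\begin{proof}
We use standard facts on Enriques surfaces in characteristic different from \(2\) \cite{CD}. The nef cone contains a chamber of the reflection group of \(\mathbf U \oplus \mathbf E_8(-1)\). The Weyl vector of this chamber is an ample class of square \(1240\), and a fixed multiple of it is very ample without higher cohomology. Let \(\cH\) be the open subscheme of the corresponding Hilbert scheme over \(\IZ[1/2]\) which parametrizes Enriques surfaces. It is of finite type.

At a place of good reduction above \(\ell \neq 2\), the special fiber is an Enriques surface with \(H^2(\cO) = 0\), so the embedding lifts. Hence \(Y\) comes from a point of \(\cH\) which is integral at that place.

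The period map \(\pi \colon \cH_\IC \to X \setminus Z\) is algebraic by Borel's theorem, and open by the local Torelli theorem. So the fibers over special points are dense. A K3 surface with CM is defined over \(\Qbar\) \cite{PSS}, together with its automorphisms. Each of these fibers is therefore defined over \(\Qbar\). It follows that the graph of \(\pi\) is defined over a number field.

Outside a finite set \(S_1 \ni 2\), the map \(\pi\) extends to a morphism from \(\cH\) to the complement of the closure of \(Z\) in the model of \(X\). So \(x\) does not reduce into this closure at any place above \(\ell\).
\end{proof}

The period points of the surfaces in Theorem~\ref{thm:enriques} are special and, by Lemma~\ref{lem:reduction}, \((S \cup S_1)\)-integral. By Theorem~\ref{thm:heegner}, all but finitely many of them lie in \(E\). Lemma~\ref{lem:affine} describes the components of \(E\) and shows that \(\rho \geq 22-4 = 18\) along them. \qed

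\begin{remark} \label{rmk:others}
The last step of Lemma~\ref{lem:reduction} applies to any scheme of finite type over \(\IZ\) with a period map to \(X \setminus Z\) defined over \(\Qbar\). For polarized K3 surfaces and cubic fourfolds, the period maps are defined over \(\Qbar\) by \cite{MP}. Thus the polarized K3 surfaces of degree \(2d\) with CM which extend to smooth K3 surfaces with an ample polarization at all places outside \(S\) lie, with finitely many exceptions, on finitely many special subvarieties disjoint from the discriminant.

The moduli space of smooth cubic fourfolds is affine and is the complement of a Heegner divisor \cite{Laz,Loo}. By Lemma~\ref{lem:affine}, only finitely many cubic fourfolds over \(\Qbar\) with CM and transcendental lattice of rank at least \(6\) extend to smooth cubics at all places outside \(S\).
\end{remark}

\end{document}
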